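\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Cb}{\mathbb{C}}
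\newcommand{\Db}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Domains with $\Cc^1$ boundary covering finite volume manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ball is the only bounded domain with $\Cc^1$ boundary, up to biholomorphism, that covers a compact manifold or, more generally, a complete K\"ahler manifold of finite volume. This strengthens a theorem of Zimmer and proves a conjecture of his, both stated for $\Cc^{1,1}$ boundaries. The result fails for Lipschitz boundaries.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\Cb^d$ be a bounded domain. By a theorem of H. Cartan, its biholomorphisms form a Lie group $\Aut(\Omega)$ whose action on $\Omega$ is proper. We say that a discrete group $\Gamma\le\Aut(\Omega)$ has \emph{finite covolume} if it preserves some complete K\"ahler metric on $\Omega$ for which $\Gamma\backslash\Omega$ has finite volume. When such a group exists, $\Omega$ \emph{has a finite volume quotient}. The action need not be free. Every co-compact discrete group has finite covolume, as one sees by using the Bergman metric.

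Our main result determines the domains with $\Cc^1$ boundary that have such a quotient.

\begin{theorem}\label{thm:main}
A bounded domain in $\Cb^d$ which has $\Cc^1$ boundary and a finite volume quotient is biholomorphic to the unit ball.
\end{theorem}

The bidisk has Lipschitz boundary and covers a product of compact Riemann surfaces, so $\Cc^1$ cannot be replaced by Lipschitz. For compact quotients and $\Cc^2$ boundaries, Theorem~\ref{thm:main} goes back to Wong~\cite{W} and Rosay~\cite{R}. The closest earlier result is the following.

\begin{theorem}[Zimmer~\cite{Z1}]\label{thm:Z}
A bounded domain in $\Cb^d$ which has $\Cc^{1,1}$ boundary and covers a compact manifold is biholomorphic to the unit ball.
\end{theorem}

Zimmer's proof traps the domain between two tangent balls and rescales at the point of tangency. A $\Cc^1$ domain need not contain the inner ball, and we will rescale a vector field instead of the domain.

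Our argument is local. Call $\xi\in\partial\Omega$ a \emph{peak point} if there are a neighborhood $U$ of $\xi$ and a continuous function on $\overline\Omega\cap U$ which is plurisubharmonic on $\Omega\cap U$, vanishes at $\xi$, and is negative elsewhere. Every bounded domain has a peak point, so Theorem~\ref{thm:main} is a special case of the next result.

\begin{theorem}\label{thm:local}
Let $\Omega\subset\Cb^d$ be a bounded domain which either has a finite volume quotient or is homogeneous. If $\partial\Omega$ is $\Cc^1$ near some peak point, then $\Omega$ is biholomorphic to the unit ball.
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item In particular, no bounded symmetric domain of rank at least two is biholomorphic to a bounded domain with $\Cc^1$ boundary. For $\Cc^{1,1}$ boundaries this is~\cite[Corollary 1.2]{Z1}.
\item The bidisk has both smooth boundary points and peak points, so the two conditions must be imposed at the same point.
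\item The Wong--Rosay theorem only needs $\Aut(\Omega)$ to act co-compactly. We do not treat that hypothesis in general, only the discrete and transitive cases.
\end{enumerate}
\end{remark}

\subsection{Zimmer's conjecture}
The following statement was proved in~\cite{Z2} for free actions and $\Cc^2$ boundaries, and conjectured in~\cite{Z1} for free actions and $\Cc^{1,1}$ boundaries.

\begin{corollary}\label{cor:conj}
Let $\Omega\subset\Cb^d$ be a bounded pseudoconvex domain with $\Cc^1$ boundary and let $\Gamma\le\Aut(\Omega)$ be discrete. If one of the Bergman, K\"ahler--Einstein, and Kobayashi--Eisenman volumes of $\Gamma\backslash\Omega$ is finite, then $\Omega$ is biholomorphic to the unit ball.
\end{corollary}

Other results below $\Cc^2$ regularity assume extra structure. Convex domains with $\Cc^{1,\epsilon}$ boundary are treated in~\cite{Z2}. Kuai--Liu--Wu~\cite{KLW}, extending a theorem of Frankel~\cite{F1}, showed that a bounded convex domain with a quotient of finite K\"ahler--Einstein volume is symmetric. Pu--Wang~\cite{PW} showed that a bounded pseudoconvex domain with piecewise $\Cc^2$ boundary and such a quotient is a product of balls. Semialgebraic bounded domains with compact quotient are shown to be symmetric in~\cite{OAI}.

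\subsection{Outline of the proof of Theorem~\ref{thm:local}}
We keep the three-step plan of~\cite{Z1}, with a different argument for each step. The main object is the cone $\Wc$ of complete holomorphic vector fields $A$ such that the flow of $iA$ exists for all positive times.

\medskip

\emph{Step 1:} Pull back the constant inward normal field by automorphisms converging to the peak point. After normalization, these fields converge to a nonzero element of $i\Wc$. Rescaled translations were used to construct one-parameter groups on convex domains in~\cite{F1,KLW}.

\medskip

\emph{Step 2:} We show that a finite volume quotient forces $\Omega$ to be symmetric. The splitting theorem of Frankel and Nadel~\cite{F2,N} needs a compact quotient, and its extension in~\cite{KLW} needs uniform squeezing, so neither applies. We use the cone to prove directly that $\Omega\cong D\times Y$, where $D$ is symmetric and $\Wc$ is tangent to $D$. If $\dim Y>0$, a maximum principle then selects automorphisms for which the limit in Step 1 cannot be tangent to $D$.

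\medskip

\emph{Step 3:} A homogeneous $\Omega$ is a Siegel domain over a cone in some $\Rb^k$. It contains a holomorphic disk with one left inverse for each ray in the interior of the dual cone. We show that, on a boundary set of positive measure, the differentials of all these left inverses become conormal to $\partial\Omega$. This is modeled on Lempert's stationary disks~\cite{L}. The Luzin--Privalov theorem then forces $k=1$.

\section{Preliminaries}

\subsection{Notation}
We write $\Db$ for the unit disk, $\Hc=\{\re\lambda>0\}\subset\Cb$, $e_1=(1,0,\dots,0)$, $\ip{z,w}=\sum z_j\overline{w_j}$, and $\delta(z)=\dist(z,\partial\Omega)$. Convergence of holomorphic maps is always locally uniform. We allow sequences of maps which, on any given compact set, are only defined for large $n$.

\subsection{$\Cc^1$ boundaries}
Suppose that $\Omega$ has a $\Cc^1$ defining function with nonzero gradient near $\xi\in\partial\Omega$, and let $\nu$ be the inward unit normal at $\xi$. The mean value theorem gives the following.

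\begin{observation}\label{obs:C1}\
\begin{enumerate}
\item For every $\epsilon>0$ there is $r>0$ such that $z+v\in\Omega$ whenever $z\in\Omega$, $\norm{z-\xi}<r$, $\norm v<r$, and $\re\ip{v,\nu}\ge\epsilon\norm v$.
\item If $p_n\in\Omega$ and $p_n\to\xi$, then each compact subset of $\{v:\re\ip{v,\nu}>-1\}$ lies in $(\Omega-p_n)/\delta(p_n)$ for large $n$.
\item If $\xi=0$ and $\nu=e_1$, then near $0$ we have $\Omega=\{\tau>0\}$, where $\tau(z)-\re z_1$ is a $\Cc^1$ function of $(\im z_1,z_2,\dots,z_d)$. Moreover $\delta\le\tau\le2\delta$ on $\Omega$ near $0$.
\end{enumerate}
\end{observation}

\subsection{Peak points}
Suppose $0$ is a peak point of $\Omega$. Taking the maximum of a local peak function and a negative constant close to zero, and extending by that constant, we obtain a continuous function $u$ on $\overline\Omega$ which is plurisubharmonic on $\Omega$, vanishes at $0$, and is negative elsewhere. We reserve the letter $u$ for this function.

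\begin{observation}\label{obs:peak}
Let $N$ be a connected complex manifold, $f_n:N\to\Omega$ holomorphic, and $(q_n)$ relatively compact in $N$. If $f_n(q_n)\to0$, then $f_n\to0$.
\end{observation}

Indeed, for any subsequential limit $f$, the plurisubharmonic function $u\circ f$ attains its maximum value $0$.

\begin{definition}
A bounded domain $\Omega$ is \emph{admissible} if it carries a complete K\"ahler metric, $0$ is a peak point, $\partial\Omega$ is $\Cc^1$ near $0$ with inward normal $e_1$ at $0$, and some sequence in $\Aut(\Omega)$ converges to the constant map $0$.
\end{definition}

\begin{lemma}\label{lem:taut}
Let $\Omega$ be admissible.
\begin{enumerate}
\item If $N$ is connected, holomorphic maps $f_n:N\to\Omega$ converge to $f$, and $f(N)$ meets $\Omega$, then $f(N)\subset\Omega$.
\item Every holomorphic map $f:\Db\setminus\{0\}\to\Omega$ extends to a holomorphic map $\Db\to\Omega$.
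\end{enumerate}
\end{lemma}

\begin{proof}
For a small ball $U$ centered at $0$, the domain $\Omega\cap U$ has Lipschitz boundary and a complete K\"ahler metric. A complete K\"ahler domain in $\Cb^d$ which is the interior of its closure is pseudoconvex (Diederich--Pflug~\cite{DP}, extending Ohsawa~\cite{O1}). A bounded pseudoconvex Lipschitz domain is hyperconvex (Demailly~\cite{D}). So there is a continuous function $\rho$ on $\overline{\Omega\cap U}$ which is zero on the boundary, and negative and plurisubharmonic inside.

(1) Suppose $f(a)\in\Omega$ and let $N'\Subset N$ be a connected open set containing $a$. By Observation~\ref{obs:peak}, if $\varphi\in\Aut(\Omega)$ sends $f(a)$ close enough to $0$, then $\varphi f_n(N')\subset\frac12U$ for large $n$. Let $F$ be a subsequential limit of $\varphi f_n$ on $N'$. Then $\rho\circ F\le0$ is plurisubharmonic and negative at $a$, hence negative everywhere. So $F(N')\subset\Omega$ and $f=\varphi^{-1}F$ on $N'$.

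(2) Choose $\varphi\in\Aut(\Omega)$ sending $f(\{\abs\lambda=1/2\})$ into $\frac12U$. The bounded map $\varphi f$ extends across $0$ to a map $F$, and $F(\frac12\overline\Db)\subset\frac12U$. The function $\rho\circ F$ is continuous on $\frac12\overline\Db$ and subharmonic away from $0$, hence subharmonic. So $\rho(F(0))<0$, and $\varphi^{-1}F$ is the extension.
\end{proof}

\subsection{Forward complete vector fields}
A holomorphic vector field $X:\Omega\to\Cb^d$ is \emph{forward complete} if all solutions of $\dot z=X(z)$ exist for all positive times. We identify the Lie algebra $\fr g$ of $\Aut(\Omega)$ with the holomorphic vector fields that are complete in real time, and set
\[
\Wc=\{A\in\fr g: iA\text{ is forward complete}\}.
\]
For $X\in i\Wc$, the commuting flows of $X$ and $iX$ combine to a semigroup of injective holomorphic maps $\phi_t:\Omega\to\Omega$, $t\in\overline\Hc$. It is holomorphic in $t\in\Hc$, with $\partial_t\phi_t=X\circ\phi_t$. For symmetric domains, such cones and semigroups are classical~\cite{V,Ol}.

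\begin{lemma}\label{lem:cone}
Let $\Omega$ be admissible.
\begin{enumerate}
\item Let $X$ be a holomorphic vector field with local flow $\phi_t$. Suppose there are a ball $B\subset\Omega$ and $t_0>0$ such that, for $0\le t\le t_0$, the map $\phi_t|_B$ is defined and is a pointwise limit of holomorphic self-maps of $\Omega$. Then $X$ is forward complete.
\item The forward complete holomorphic vector fields form a closed convex cone.
\item $\Wc$ is a closed convex cone, invariant under $\Ad(\Aut(\Omega))$, and $\Wc\cap-\Wc=\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Vitali's theorem and Lemma~\ref{lem:taut}, $\phi_t$ extends to a holomorphic self-map of $\Omega$, depending continuously on $t\in[0,t_0]$. The identity $\phi_t(z)=z+\int_0^tX(\phi_s(z))\,ds$ extends from $B$ to $\Omega$. So every trajectory exists for time $t_0$, and hence for all positive times.

(2) Apply (1), using continuous dependence of local flows for limits and the Lie product formula for sums.

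(3) Only the last assertion remains. If $\pm A\in\Wc$, the complex trajectories of $A$ are bounded entire curves, so $A=0$.
\end{proof}

\section{Domains with finite volume quotients}

In this section $\Gamma\le\Aut(\Omega)$ has finite covolume with respect to a complete K\"ahler metric $g$. We collect some known consequences. For the first two parts of the next proposition compare~\cite{KLW,PW}. The third part and its proof are due to V. Lin, see~\cite{LZ}.

\begin{proposition}\label{prop:liouville}\
\begin{enumerate}
\item Every bounded $\Gamma$-invariant $g$-subharmonic function on $\Omega$ is constant.
\item If $w$ is bounded and plurisubharmonic and $B\subset\Omega$ is open and nonempty, then $\sup_{\Gamma B}w=\sup_\Omega w$. If $f$ is bounded and holomorphic and $p\in\Omega$, then $\sup_{\Gamma p}\abs f=\sup_\Omega\abs f$.
\item The centralizer of $\Gamma$ in $\Aut(\Omega)$ is trivial.
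\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $v$ be such a function. We may assume $v\ge0$, and $v\in W^{1,2}_{\rm loc}$ since it is bounded and subharmonic. By completeness, there are compactly supported cutoffs $\eta_R$ on $\Gamma\backslash\Omega$, equal to $1$ on the ball of radius $R$ about a fixed point, with $\abs{\nabla\eta_R}\le1/R$. Testing $\Delta v\ge0$ against $\eta_R^2v$ gives
\[
\int_{\Gamma\backslash\Omega}\eta_R^2\abs{\nabla v}^2\le4\int_{\Gamma\backslash\Omega}v^2\abs{\nabla\eta_R}^2=O(R^{-2}).
\]
So $v$ is constant.

(2) The upper semicontinuous regularization of $\sup_\gamma w\circ\gamma$ is invariant and plurisubharmonic. It is $g$-subharmonic because $g$ is K\"ahler, so it is constant. This constant is at least $\sup_\Omega w$ and at most $\sup_{\Gamma B}w$. When $w=\abs f$, the supremum is already continuous by the Cauchy estimates, so we can evaluate it at $p$.

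(3) Suppose $c$ commutes with $\Gamma$. Let $f$ be a coordinate function and $s=\sup\abs{f\circ c-f}$. Choose $\gamma_n\in\Gamma$ so that $\abs{(f\circ c-f)(\gamma_np)}\to s$ and $f\circ\gamma_n$ converges to some $F$. By the maximum principle, $F\circ c-F$ is a constant of modulus $s$. Then $\abs{F\circ c^n-F}=ns$ for all $n$, so $s=0$.
\end{proof}

\begin{corollary}\label{cor:adm}
A domain satisfying the hypotheses of Theorem~\ref{thm:local} is admissible after a translation and a unitary change of coordinates.
\end{corollary}

\begin{proof}
Move the peak point to $0$ and its normal to $e_1$. In the finite volume case, apply Proposition~\ref{prop:liouville}(2) to $u$ with $B\Subset\Omega$, and then Observation~\ref{obs:peak}. In the homogeneous case, the Bergman metric is complete and Observation~\ref{obs:peak} applies directly.
\end{proof}

\section{Rescaling the normal field}

\begin{proposition}\label{prop:rescale}
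Let $\Omega$ be admissible and let $\varphi_n\in\Aut(\Omega)$ converge to $0$. After passing to a subsequence, there are $c_n>0$ such that the vector fields
\[
X_n(z)=c_n\varphi_n'(z)^{-1}e_1
\]
converge to some $X\in i\Wc\setminus\{0\}$. Moreover, if $q_n\to q\in\Omega$, then
\begin{enumerate}
\item $c_n=O\big(\delta(\varphi_n(q_n))\big)$,
\item $c_n=o\big(\delta(\varphi_n(q_n))\big)$ if $X(q)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix balls $B'\Subset B\Subset\Omega$ and choose $c_n$ so that $\max_{\overline B}\norm{X_n}=1$. There is $t_0>0$ such that, for $\abs t\le t_0$, the complex flow of $X_n$ is defined on $B'$ and stays in a fixed compact subset of $B$. It is given by
\[
T_n(t,z)=\varphi_n^{-1}\big(\varphi_n(z)+tc_ne_1\big).
\]
Since the diameter of $\varphi_n(B)$ tends to zero, so does $c_n$. By Observation~\ref{obs:C1}(1), the same formula therefore defines $T_n$ on any compact subset of $\Hc\times\Omega$ for large $n$.

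Pass to a subsequence so that $X_n\to X$ on $B$ and $T_n\to T$ on $\Hc\times\Omega$. For $z\in B'$ and small $t\in\Hc$, the map $T$ is the flow of $X$. Hence $T$ takes values in $\Omega$ by Lemma~\ref{lem:taut}, and $\det\partial_zT\not\equiv0$. By Hurwitz's theorem $\det\partial_zT$ has no zeros. The identity
\[
X_n=(\partial_zT_n)^{-1}\partial_tT_n
\]
now shows that $X_n$ converges on all of $\Omega$. The limit $X$ satisfies $\max_{\overline B}\norm X=1$. By Lemma~\ref{lem:cone}(1), $e^{i\theta}X$ is forward complete for $\abs\theta<\pi/2$. By Lemma~\ref{lem:cone}(2), this persists for $\theta=\pm\pi/2$. Thus $X\in i\Wc$.

Finally, there is $a>0$ such that the trajectory of $X$ through $q$ exists on $[-a,0]$, and $a$ is arbitrary if $X(q)=0$. For large $n$ the trajectory of $X_n$ through $q_n$ exists on the same interval. So $\varphi_n(q_n)-tc_ne_1\in\Omega$ for $0\le t\le a$. Observation~\ref{obs:C1}(3) gives $ac_n\le2\delta(\varphi_n(q_n))$, which proves (1) and (2).
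\end{proof}

\section{The structure of the cone}

Throughout this section $\Omega$ is admissible and $\Gamma\le\Aut(\Omega)$ has finite covolume with respect to $g$. By Proposition~\ref{prop:rescale}, $\Wc\ne\{0\}$. Our goal is the following splitting.

\begin{proposition}\label{prop:split}
There are a connected Lie subgroup $S\le\Aut(\Omega)$, a bounded convex circular symmetric domain $D\subset\Cb^k$ on which $S$ acts holomorphically and transitively, a closed connected complex submanifold $Y\subset\Omega$, and a biholomorphism
\[
\Theta:D\times Y\to\Omega,\qquad\Theta(s\cdot0,y)=sy\quad(s\in S),
\]
with the following properties.
\begin{enumerate}
\item $\Wc$ is contained in the Lie algebra of $S$.
\item Every element of some finite index subgroup of $\Gamma$ has the form $s\gamma$, where $s\in S$ and $\gamma$ commutes with $S$.
\item If $\gamma\in\Aut(\Omega)$ commutes with $S$, then $\gamma Y=Y$ and $\gamma\Theta(x,y)=\Theta(x,\gamma y)$.
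\end{enumerate}
\end{proposition}

\subsection{Abelian ideals}
As in Nadel's work~\cite{N}, we study an abelian ideal through a wedge product of its vector fields. Here the contradiction comes from the symmetry of the heat kernel.

\begin{lemma}\label{lem:abelian}
If $\fr a\subset\fr g$ is an $\Ad(\Gamma)$-invariant abelian subalgebra, then $\fr a\cap\Wc=\{0\}$.
\end{lemma}

\begin{proof}
Suppose not. Replacing $\fr a$ by the span of $\fr a\cap\Wc$, we may assume that it has a basis $A_1,\dots,A_l\in\Wc$. Define
\[
\sigma=A_1\wedge\dots\wedge A_l:\Omega\to\textstyle\bigwedge^l\Cb^d.
\]
Each element of $\Gamma$ multiplies $\sigma$ by a nonzero constant. So the set
\[
E=\{(z,w)\in\Omega\times\Omega:\norm{\sigma(w)}_g>\norm{\sigma(z)}_g\}
\]
is invariant under the diagonal action of $\Gamma$.

We first check that $\sigma\not\equiv0$. The closure of $\exp\fr a$ is a connected abelian Lie group, so it has only countably many compact subgroups. The fixed set of each nontrivial one is a proper analytic subset of $\Omega$. Hence some $p\in\Omega$ has trivial stabilizer in this group. If $A,B\in\fr a$ and $(A+iB)(p)=0$, then $A+iB$ vanishes along the orbit of $p$, and $s+it\mapsto\exp(sA+tB)p$ is a bounded entire curve. It is constant, so $A=B=0$. Thus $\sigma(p)\ne0$.

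Let $\phi^j_t$ be the semigroup of $iA_j$ and put $\phi=\phi^1_1\circ\dots\circ\phi^l_1$. The Cauchy estimate in $t$ shows that $A_j\circ\phi^j_1$ is bounded. The semigroups commute, so $\phi'A_j=A_j\circ\phi$ is bounded for every $j$. Since $\phi$ is open, we can choose $l$ components $f=(f_1,\dots,f_l)$ of $\phi$ such that
\[
h=(df_1\wedge\dots\wedge df_l)(\sigma)
\]
is not identically zero. Both $f$ and $h$ are bounded and holomorphic, and after scaling $f$ we have $\abs h\le1$. For a dimensional constant $C$,
\begin{equation}\label{eq:h}
\abs h\le C\norm{df}_g^l\norm\sigma_g.
\end{equation}

Let $P_t$ be the minimal heat semigroup of $(\Omega,g)$, with kernel $p_t(z,w)$; see~\cite{G} for the standard facts used here. The function $v=\int_0^\infty e^{-t}(1-P_t1)\,dt$ is bounded and invariant, and $\Delta v=v\ge0$. By Proposition~\ref{prop:liouville} it is constant, hence zero. So $P_t1=1$. If $\Fc$ is a measurable fundamental domain for $\Gamma$, then
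\[
\Pb_t=\Vol(\Fc)^{-1}p_t(z,w)\,d\!\Vol(z)\,d\!\Vol(w)
\]
is a probability measure on $\Fc\times\Omega$. Since $p_t$ is symmetric and $\Gamma$-invariant, the image of $\Pb_t$ in $\Gamma\backslash(\Omega\times\Omega)$ is invariant under exchanging $z$ and $w$. Therefore
\begin{equation}\label{eq:half}
\Pb_t(E)\le1/2\quad\text{for all }t>0.
\end{equation}

The function $-\log\abs h$ is nonnegative and superharmonic, so $P_t(-\log\abs h)\le-\log\abs h$. For $0<\epsilon<1$, Markov's inequality gives
\[
\Pb_t\big(\abs{h(w)}<\epsilon\big)\le\frac1{\Vol(\Fc)}\int_\Fc\min\left\{1,\frac{\log\abs{h}}{\log\epsilon}\right\}d\!\Vol.
\]
The right side is independent of $t$ and tends to zero with $\epsilon$. Likewise $\sup\norm f^2-\norm f^2$ is nonnegative and superharmonic, so
\[
\int_0^\infty P_t\big(\Delta\norm f^2\big)\,dt\le\sup\norm f^2.
\]
As $\Delta\norm f^2$ is a positive constant times $\norm{df}_g^2$, there are times $t_n$ with $\int\norm{df(w)}_g^2\,d\Pb_{t_n}\to0$. By~\eqref{eq:h}, $\Pb_{t_n}(\norm{\sigma(w)}_g\le R)\to0$ for every $R$. The distribution of $z$ does not depend on $t$, so $\Pb_{t_n}(E)\to1$. This contradicts~\eqref{eq:half}.
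\end{proof}

The leading coefficient and averaging arguments below are standard in the theory of invariant cones, compare~\cite{V}.

\begin{lemma}\label{lem:simple}
Every nonzero closed convex subcone $\Wc'\subset\Wc$ which is invariant under $\Ad(\Aut(\Omega))$ contains a nonzero element of a noncompact simple ideal of $\fr g$.
\end{lemma}

\begin{proof}
Let $\fr h$ be the ideal spanned by $\Wc'$, and let $\fr n$ be the nilradical of $\fr h$. By Lemma~\ref{lem:abelian}, the centers of $\fr n$ and $\fr h$ meet $\Wc'$ only in $0$.

Suppose that $N\in\fr h$ is $\ad$-nilpotent, $A\in\Wc'$, and $[N,A]\neq0$. Then $t\mapsto e^{t\ad N}A$ is a nonconstant polynomial with values in $\Wc'$. Its leading coefficient lies in $\Wc'$, so $(\ad N)^mA\in\Wc'\setminus\{0\}$ for some $m\ge1$.

If $\fr n$ were not central in $\fr h$, this would give a nonzero element of $\Wc'\cap\fr n$. Repeating the construction down the lower central series would give one in the center of $\fr n$, which is impossible. So $\fr n$ is central and $\fr h$ is reductive. The simple ideals of $\fr h$ are then ideals of $\fr g$.

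If none of them were noncompact, the inner automorphism group of $\fr h$ would be compact. Averaging a nonzero element of $\Wc'$ over it would give a central element of $\Wc'$, nonzero because $\Wc'$ contains no line. So $\fr h$ has a noncompact simple ideal. Apply the construction above to a nonzero nilpotent element $N$ of that ideal.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:split}}
Let $\fr s=\bigoplus\fr s_j$ be the sum of the noncompact simple ideals of $\fr g$ that meet $\Wc\setminus\{0\}$, and let $S$ be the corresponding connected subgroup. The ideal $\fr s$ is nonzero by Lemma~\ref{lem:simple}, and is invariant under $\Ad(\Aut(\Omega))$.

Replace $\Gamma$ by the finite index subgroup acting on $\fr s$ by inner automorphisms. It still has finite covolume, and (2) holds. The center of $S$ now commutes with $\Gamma$, so it is trivial by Proposition~\ref{prop:liouville}(3). Thus $\Ad$ identifies $S$ with the inner automorphism group of $\fr s$, which is closed in ${\rm GL}(\fr s)$. In particular, $S$ acts properly on $\Omega$.

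Let $K=\prod K_j$ be a maximal compact subgroup of $S$, with Lie algebra $\fr k$. It is connected. The cone $\Wc\cap\fr s_j$ spans $\fr s_j$. Averaging one of its interior points over $K_j$ gives a $K_j$-fixed interior point $Z_j\ne0$. Hence $S/K$ is Hermitian symmetric, see~\cite[Chapter VIII]{H}. Multiply the $Z_j$ by suitable positive constants and put $Z=\sum Z_j$. The Harish-Chandra embedding then realizes $S/K$ as a bounded convex domain $D\subset\Cb^k$, where $K$ is the stabilizer of $0$ and $\exp(\theta Z)$ is multiplication by $e^{i\theta}$. Note that $Z$ is interior to $\Wc\cap\fr s$ in $\fr s$.

Let $\phi_t$ be the semigroup of $iZ$ on $\Omega$. Since $\exp(2\pi Z)=\id$, we can define $r_\lambda$ for $0<\abs\lambda\le1$ by $r_{e^{-t}}=\phi_t$. Then $r_{e^{i\theta}}=\exp(\theta Z)$. By Lemma~\ref{lem:taut}(2), the family extends to a self-map $r_0$ of $\Omega$, and for $\abs\lambda<1$
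\begin{equation}\label{eq:fourier}
r_\lambda=\sum_{m\ge0}\lambda^mf_m,\qquad f_m=\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}r_{e^{i\theta}}\,d\theta.
\end{equation}
Each $f_m:\Omega\to\Cb^d$ is bounded and holomorphic. As $r_\lambda r_0=r_0$, the set
\[
Y:=r_0(\Omega)=\{Z=0\}
\]
is the fixed set of the circle $\exp(\Rb Z)$. So it is a closed connected complex submanifold. For $y\in Y$, Equation~\eqref{eq:fourier} shows that the circle acts on $T_y\Omega$ with nonnegative weights, and that $f_m'(y)$ is the projection onto the space of weight $m$.

As in~\cite{KLW}, the splitting will be the orbit map on the fixed set.

\begin{lemma}
The formula $\Theta(s\cdot0,y)=sy$ defines an injective holomorphic map $D\times Y\to\Omega$ with closed image.
\end{lemma}

\begin{proof}
The group $K$ commutes with the circle, so it preserves $Y$. If $A\in\fr k$, then $Z\pm\epsilon A\in\Wc$ for small $\epsilon>0$. On $Y$ these fields equal $\pm\epsilon A$. So $A|_Y$ is complete in complex time, and vanishes by Liouville's theorem. Thus $K$ fixes $Y$ pointwise, and $\Theta$ is well defined and smooth.

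The stabilizer in $S$ of any $y\in Y$ is compact and contains $K$, so it equals $K$. If $sy\in Y$, then $s$ normalizes $K$, so $s\in K$. This proves injectivity.

Let $L:\Cb^k\to T_y\Omega$ be the real differential of $\Theta(\cdot,y)$ at $0$. It satisfies $L(e^{i\theta}x)=r_{e^{i\theta}}'(y)Lx$. Its antilinear part takes values in the space of weight $-1$, so it is zero. Hence $d\Theta$ is complex linear along $\{0\}\times Y$, and everywhere by equivariance.

Finally, suppose $s_ny_n\to p\in\Omega$. The element $s_nr_{-1}s_n^{-1}$ fixes $s_ny_n$, so it stays in a compact subset of $S$. On $D$ it is the geodesic symmetry at $s_n\cdot0$, so it moves $0$ by twice the distance from $0$ to $s_n\cdot0$. Hence a subsequence of $s_n$ converges to some $s\in S$, and $s^{-1}p\in Y$.
\end{proof}

\begin{lemma}
$\Theta$ is a biholomorphism.
\end{lemma}

\begin{proof}
Let $N=d-\dim Y$. By injectivity $N\ge k$. If $N=k$, the image is open and closed, and we are done. Suppose that $N>k$.

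Fix $y_0\in Y$. By the description of $f_m'(y_0)$, there are components $h_1,\dots,h_N$ of the maps $f_m$, $m\ge1$, such that $(r_0,h_1,\dots,h_N):\Omega\to Y\times\Cb^N$ is a local biholomorphism at $y_0$. By~\eqref{eq:fourier}, $f_m\circ\Theta$ is the part of $\Theta(x,y)$ which is homogeneous of degree $m$ in $x$. So $r_0\Theta(x,y)=y$, and each $h_j\circ\Theta$ belongs to $R[x_1,\dots,x_k]$, where $R$ is the integral domain of bounded holomorphic functions on $Y$.

Since $N>k$, these $N$ polynomials satisfy a nonzero polynomial relation $P(y;T_1,\dots,T_N)$ with coefficients in $R$. The function
\[
z\mapsto P\big(r_0(z);h_1(z),\dots,h_N(z)\big)
\]
is bounded, holomorphic, and not identically zero near $y_0$. It vanishes on $SY$. This set is $\Gamma$-invariant by (2), since automorphisms commuting with $S$ preserve $\{Z=0\}$. This contradicts Proposition~\ref{prop:liouville}(2).
\end{proof}

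Property (3) is now immediate. For (1), write $\fr g=\fr s\oplus\fr s'$, where $\fr s'$ is the centralizer of the semisimple ideal $\fr s$. In the coordinates $\Theta$, the elements of $\fr s$ are vector fields on $D$, and those of $\fr s'$ are vector fields on $Y$. So the $\fr s'$-component of an element of $\Wc$ again lies in $\Wc$. But $\Wc\cap\fr s'=\{0\}$, by Lemma~\ref{lem:simple} and the definition of $\fr s$. This completes the proof of Proposition~\ref{prop:split}.

\section{The second factor is a point}

\begin{proposition}\label{prop:symmetric}
An admissible domain with a finite volume quotient is biholomorphic to a bounded symmetric domain.
\end{proposition}

\begin{proof}
Use the notation of Proposition~\ref{prop:split}, and let $\pi:\Omega\to D$ be the first component of $\Theta^{-1}$. Suppose for a contradiction that $\dim Y>0$. Fix a nonempty open set $B\Subset Y$, and let $L$ be the centralizer of $S$ in $\Aut(\Omega)$.

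\medskip
\noindent\textbf{Claim:} If $w$ is a bounded continuous plurisubharmonic function on $Y$, then $w\to\sup_Yw$ along some sequence in $LB$ that leaves every compact subset of $Y$.
\medskip

Applying Proposition~\ref{prop:liouville}(2) to the pullback of $w$ to $\Omega$ and the open set $\Theta(D\times B)$ gives $\sup_{LB}w=\sup_Yw$. If $w$ is nonconstant, a maximizing sequence leaves every compact set by the maximum principle. If $w$ is constant, use the sequence obtained from the nonconstant function $\norm y^2$. This proves the claim.

By Observations~\ref{obs:C1} and~\ref{obs:peak}, there is $r>0$ such that every holomorphic map $F:D\to\Omega$ with $u(F(0))>-r$ satisfies $F(\frac12D)+te_1\subset\Omega$ for $0\le t<r$. Choose $s_n\in S$ and $y_n\in Y$ with $s_ny_n\to0$. Put $u_n(y)=u(s_ny)$ and $\epsilon_n=-u_n(y_n)$, so that $\epsilon_n\to0$. The map
\[
Q_n(t,x,y)=\pi s_n^{-1}\big(s_n\Theta(x,y)+te_1\big)\in D
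\]
is defined for $0\le t<r$, $x\in\frac12D$, and $u_n(y)>-r$. Since $Q_n(0,x,y)=x$, there is $t_n\in(0,r/n)$ such that the holomorphic function
\[
J_n(y)=\det\partial_xQ_n(t_n,0,y)
\]
satisfies $\abs{J_n(y_n)}>3/4$. By the Cauchy estimates, $\abs{J_n}\le M$ on $\{u_n>-r\}$, with $M$ independent of $n$.

The function
\[
w_n=\max\left\{0,\ \abs{J_n}+\frac{u_n}{4\epsilon_n}\right\}
\]
vanishes where $u_n\le-4M\epsilon_n$. So for large $n$ it extends by zero to a bounded continuous plurisubharmonic function on $Y$, with $w_n(y_n)>1/2$. By the claim, there are $\gamma_n\in L$ and $q_n\in B$ such that
\[
w_n(\gamma_nq_n)>1/2\quad\text{and}\quad\delta(s_n\gamma_nq_n)<t_n/n.
\]
The first inequality gives $\abs{J_n(\gamma_nq_n)}>1/2$ and $u(s_n\gamma_nq_n)>-4M\epsilon_n$. Hence $\varphi_n:=s_n\gamma_n$ converges to $0$, by Observation~\ref{obs:peak}.

Pass to a subsequence so that $q_n\to q\in Y$, and let $c_n,X_n,X$ be given by Proposition~\ref{prop:rescale}. Then $c_n/t_n\to0$. Consider
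\[
F_n(t,z)=\pi s_n^{-1}\big(\varphi_n(z)+te_1\big)\in D.
\]
For $z$ in a compact set and $n$ large, this is defined on the disk $\abs{t-t_n}<t_n/2$. The Cauchy estimate on that disk gives
\[
\partial_zF_n(t_n,z)X_n(z)=c_n\partial_tF_n(t_n,z)=O(c_n/t_n).
\]
So a subsequential limit $F:\Omega\to\Cb^k$ of $F_n(t_n,\cdot)$ satisfies $F'X\equiv0$. By Proposition~\ref{prop:split}(1), $X$ is a nonzero vector field tangent to the factor $D$. Therefore $\det\partial_x(F\circ\Theta)\equiv0$. On the other hand,
\[
\abs{\det\partial_x(F\circ\Theta)(0,q)}=\lim_{n\to\infty}\abs{J_n(\gamma_nq_n)}\ge1/2.
\]
This contradiction shows that $Y$ is a point.
\end{proof}

\section{Homogeneous domains with a smooth peak point}

\begin{theorem}\label{thm:homog}
An admissible homogeneous domain is biholomorphic to the unit ball.
\end{theorem}

Fix such a domain $\Omega$. The proof needs two lemmas: a lower bound for the Bergman metric in the normal direction, and a local form of Julia's lemma.

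\subsection{The Bergman metric in the normal direction}
Let $\kappa(z)$ be the Bergman kernel of $\Omega$ on the diagonal. Let $\norm\cdot_B$ be the Bergman metric, with matrix $\partial_j\overline\partial_l\log\kappa$, and let $b(z)$ be the Bergman length of $e_1$ at $z$.

\begin{lemma}\label{lem:normal}
$\liminf_{z\to0}\delta(z)b(z)>0$.
\end{lemma}

\begin{proof}
For a holomorphic vector field $X$ with components $X^j$, define
\[
\mu_X=-\sum_j\big(\partial_jX^j+X^j\partial_j\log\kappa\big).
\]
This function transforms as a scalar under automorphisms, and
\begin{equation}\label{eq:moment}
\overline\partial_l\mu_X=-\sum_jX^j\partial_j\overline\partial_l\log\kappa.
\end{equation}

We claim that $\mu_X>0$ everywhere if $X\in i\Wc\setminus\{0\}$. The maps $\phi_t$ in the semigroup of $X$ are injective, so monotonicity of the Bergman kernel gives $(\kappa\circ\phi_t)\abs{\det\phi_t'}^2\le\kappa$ for $t\in\overline\Hc$. Differentiating at $t=0$ shows that $\mu_X$ is real and nonnegative. If $\mu_X(p)=0$, then $p$ is a critical point, so $X(p)=0$ by~\eqref{eq:moment}. The matrices $\phi_t'(p)=e^{tX'(p)}$ are bounded for $t\in\overline\Hc$, so $X'(p)$ is diagonalizable with real nonpositive eigenvalues. Its trace is $-\mu_X(p)=0$, so $X'(p)=0$. Cartan's uniqueness theorem then gives $X=0$. This proves the claim.

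Write $x=\re z_1$ and $m=\re\mu_{e_1}=-\frac12\partial_x\log\kappa$. Fix $q\in\Omega$. Any sequence $p_n\to0$ has the form $p_n=\varphi_n(q)$, where $\varphi_n\in\Aut(\Omega)$ and $\varphi_n\to0$. Along a subsequence, Proposition~\ref{prop:rescale} gives $c_n$ and $X_n\to X$, with $\re\mu_{X_n}=c_n\,m\circ\varphi_n$. By~\eqref{eq:moment}, $d\mu_X(X)=-2\norm X_B^2$. Hence
\begin{equation}\label{eq:limits}
\begin{gathered}
c_nm(p_n)\to\mu_X(q)>0,\qquad c_nb(p_n)\to\norm{X(q)}_B,\\
c_n^2\,\partial_xm(p_n)\to-2\norm{X(q)}_B^2.
\end{gathered}
\end{equation}
Since the sequence was arbitrary, $m>0$ near $0$ and
\begin{equation}\label{eq:riccati}
\partial_x(1/m)=2b^2/m^2+o(1)\quad\text{as }z\to0.
\end{equation}

Next we show that $m=O(1/\delta)$ near $0$. By homogeneity the Bergman and Kobayashi metrics are comparable. So $b\le C/\tau$ near $0$, with $\tau$ as in Observation~\ref{obs:C1}(3). Fix $0<\theta<1/d$ with $4C^2\theta<1$. Choose $t_0>0$ so that, for all $\xi\in\partial\Omega$ near $0$, the preceding estimates hold on the segment $\{\xi+te_1:0<t\le t_0\}$, with error less than $\theta/2$ in~\eqref{eq:riccati}.

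On such a segment $\tau=t$. At any point of it where $1/m=\theta t$, we have
\[
\partial_x(1/m)<2C^2\theta^2+\theta/2<\theta.
\]
So if $1/m<\theta t$ holds at $t=t_1$, then it holds on $[t_1,t_0]$. Integrating gives
\[
\kappa(\xi+t_1e_1)\ge(t_0/t_1)^{2/\theta}\kappa(\xi+t_0e_1).
\]
But $\kappa$ is bounded below by a positive constant and $\kappa=O(\delta^{-2d})$. As $2/\theta>2d$, this bounds $t_1$ below independently of $\xi$. Thus $m\le1/(\theta\tau)$ near $0$.

Return to the sequence $p_n$. If $X(q)=0$, then Proposition~\ref{prop:rescale}(2) gives $c_nm(p_n)\to0$, contrary to~\eqref{eq:limits}. So $X(q)\ne0$. By~\eqref{eq:limits} and Proposition~\ref{prop:rescale}(1), $\delta(p_n)b(p_n)$ is bounded away from zero along the subsequence. The lemma follows.
\end{proof}

\subsection{A local form of Julia's lemma}
For $y\in\Rb$ and $\epsilon>0$, let $T_\epsilon(y)=\{x+iy':\abs{y'-y}<x<\epsilon\}$.

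\begin{lemma}\label{lem:julia}
For every open set $O\subset\Hc$ there is a null set $N_O\subset\Rb$ with the following property. Suppose that $y\notin N_O$ and $T_\epsilon(y)\subset O$ for some $\epsilon>0$. If $h_n:O\to\Hc$ are holomorphic, $h_n\to\id$, and $\lambda_n\in O$ converges nontangentially to $iy$, then
\[
\liminf_{n\to\infty}\frac{\re h_n(\lambda_n)}{\re\lambda_n}\ge1.
\]
\end{lemma}

\begin{proof}
We use Privalov's sawtooth construction. The set $\{y:T_\epsilon(y)\subset O\}$ is closed. By countable subadditivity, it suffices to treat almost every point of a compact subset $E$ of it with diameter less than $\epsilon$. The set
\[
O'=\{x+iy':\dist(y',E)<x<\epsilon\}\subset O
\]
is a Jordan domain with rectifiable boundary containing $iE$. By the theorem of F. and M. Riesz~\cite[Chapter 6]{P}, a conformal map onto such a domain has a finite nonzero angular derivative at the preimage of almost every boundary point.

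Take such a point $iy\in iE$, and translate so that $y=0$. There is a conformal map $\omega:\Hc\to O'$ such that $\omega(s)/s$ has a finite nonzero nontangential limit at $0$. The limit is positive because $O'\subset\Hc$, and after rescaling $s$ it equals $1$. Put $x_n=\re\lambda_n$. The maps $s\mapsto\omega(x_ns)/x_n$ converge to the identity. So by Rouch\'e's theorem, $\lambda_n=\omega(s_n)$ for some $s_n=\lambda_n+o(x_n)$.

If $v$ is positive and harmonic on $\Hc$, then $v(x+iy')/x$ is nonincreasing in $x$ by Harnack's inequality. So for fixed $a>0$ and large $n$,
\[
\frac{\re h_n(\omega(s_n))}{\re s_n}\ge\frac{\re h_n(\omega(a+i\im s_n))}{a}.
\]
The right side converges to $\re\omega(a)/a$, which tends to $1$ as $a\to0$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:homog}}
By the theorem of Vinberg, Gindikin, and Piatetski-Shapiro~\cite{VGP}, there is a biholomorphism $\Phi=(\Phi_1,\Phi_2)$ from $\Omega$ onto a Siegel domain
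\[
\Sc=\{(z,w)\in\Cb^k\times\Cb^{d-k}:\re z-H(w,w)\in V\}.
\]
Here $V\subset\Rb^k$ is an open convex cone containing no line, and $H$ is a $\Cb^k$-valued Hermitian form, linear in the first variable, with $H(w,w)\in\overline V\setminus\{0\}$ for $w\ne0$. If $k=1$, then $\Sc$ is biholomorphic to the ball. So it suffices to show that $k=1$.

Fix $e\in V$. Let $\Lambda$ be the set of real linear forms $\ell$ on $\Rb^k$ with $\ell>0$ on $\overline V\setminus\{0\}$ and $\ell(e)=1$. It is a convex set of dimension $k-1$, and $\overline V=\bigcap_{\ell\in\Lambda}\{\ell\ge0\}$. Extend each $\ell$ complex linearly, and put
\[
f_\ell=\ell\circ\Phi_1:\Omega\to\Hc,\qquad\psi(\lambda)=\Phi^{-1}(\lambda e,0)\quad(\lambda\in\Hc).
\]
The map $\psi$ is bounded and proper into $\Omega$. So it has a nontangential limit $\xi(y)\in\partial\Omega$ at $iy$ for almost every $y\in\Rb$.

By Lemma~\ref{lem:normal}, there are $r,c>0$ such that $\delta b\ge c$ on $\Omega\cap\{u>-r\}$ and $\partial\Omega$ is $\Cc^1$ near each of its points in $\{u>-r\}$. By homogeneity we can choose $\Phi$ so that $u(\psi(1))>-r$. Since $u\circ\psi$ is bounded and subharmonic, the set $E=\{y:u(\xi(y))>-r\}$ has positive measure. Remove from $E$ the null sets $N_{\psi^{-1}(B)}$ of Lemma~\ref{lem:julia}, where $B$ runs through a countable basis of balls in $\Cb^d$.

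\begin{lemma}\label{lem:conormal}
Let $y\in E$, and let $\nu$ be the inward unit normal at $\xi(y)$. Then $\nu_1\neq0$. For every $\ell\in\Lambda$ and $1\le j\le d$, the quotient $(\partial_jf_\ell\circ\psi)/(\partial_1f_\ell\circ\psi)$ is a meromorphic function on $\Hc$ with nontangential limit $\overline{\nu_j}/\overline{\nu_1}$ at $iy$.
\end{lemma}

\begin{proof}
Let $\lambda_n=x_n+iy_n$ converge nontangentially to $iy$. It suffices to obtain the limit along a subsequence. Put $p_n=\psi(\lambda_n)$ and $\delta_n=\delta(p_n)$. Define $a_n\in\Aut(\Sc)$ and $\Psi_n$ by
\[
a_n(z,w)=\left(\frac{z-iy_ne}{x_n},\frac w{\sqrt{x_n}}\right),\qquad\Psi_n(v)=a_n\Phi(p_n+\delta_nv).
\]
Then $\Psi_n(0)=(e,0)$. By Observation~\ref{obs:C1}(2), and Montel's theorem and Lemma~\ref{lem:taut} applied to $\Phi^{-1}\Psi_n$, a subsequence converges to a holomorphic map
\[
\Psi:\{v:\re\ip{v,\nu}>-1\}\to\Sc.
\]
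By Liouville's theorem, $\Psi$ is constant on each complex hyperplane on which $\ip{v,\nu}$ is constant. So $\Psi(v)=\beta(\ip{v,\nu})$ for a holomorphic map $\beta=(\beta_1,\beta_2):\{\re t>-1\}\to\Sc$. The Bergman length of $\Psi_n'(0)e_1$ is $\delta_nb(p_n)\ge c$. Hence
\begin{equation}\label{eq:nonconstant}
\nu_1\ne0\quad\text{and}\quad\beta'(0)\ne0.
\end{equation}

Fix $t\in\Hc$ and $\ell\in\Lambda$. Put $w_n=\sqrt{x_n}\,\beta_2(t)$ and
\[
L_n(z,w)=\ell\big(z-2H(w,w_n)+H(w_n,w_n)\big).
\]
On $\Sc$ we have
\[
\re L_n=\ell\big(\re z-H(w,w)\big)+\ell\big(H(w-w_n,w-w_n)\big)>0.
\]
By Observation~\ref{obs:C1}(1), there is a ball $B\ni\xi(y)$ in our basis such that, for large $n$,
\[
h_n(\lambda)=L_n\Phi\big(\psi(\lambda)+\delta_nt\nu\big)
\]
defines a holomorphic map $\psi^{-1}(B)\to\Hc$. The set $\psi^{-1}(B)$ contains some $T_\epsilon(y)$, and $h_n\to\id$ because $\delta_n\to0$ and $w_n\to0$. So Lemma~\ref{lem:julia} gives
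\[
1\le\lim_{n\to\infty}\frac{\re h_n(\lambda_n)}{x_n}=\ell\big(\re\beta_1(t)-H(\beta_2(t),\beta_2(t))\big).
\]
As $t$ and $\ell$ were arbitrary,
\begin{equation}\label{eq:horoball}
\re\beta_1-e-H(\beta_2,\beta_2)\in\overline V\quad\text{on }\Hc.
\end{equation}

We claim that $\ell(\beta_1'(0))\ne0$ for every $\ell\in\Lambda$. The function $\ell\circ\beta_1-1$ is holomorphic near $0$, vanishes at $0$, and has nonnegative real part on $\Hc$. So it cannot have a zero of finite order at least two at $0$. Thus, if its derivative at $0$ vanishes, it is identically zero. In that case~\eqref{eq:horoball} and the strict positivity of $\ell$ force $\beta_2=0$ and $\re\beta_1=e$ on $\Hc$. Then $\beta$ is constant, contrary to~\eqref{eq:nonconstant}. This proves the claim.

Finally, convergence of the derivatives $\Psi_n'(0)$ gives
\[
\frac{\delta_n}{x_n}\,\partial_jf_\ell(p_n)\to\ell(\beta_1'(0))\,\overline{\nu_j}\qquad(1\le j\le d).
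\]
The limit is nonzero for $j=1$, and the lemma follows by taking quotients.
\end{proof}

By the Luzin--Privalov theorem~\cite[Chapter 6]{P}, a meromorphic function on $\Hc$ with nontangential limit zero on a set of positive measure vanishes identically. So the quotients in Lemma~\ref{lem:conormal} do not depend on $\ell$. Hence, for any $\ell,\ell'\in\Lambda$, the differentials $df_\ell$ and $df_{\ell'}$ are proportional at some point of $\psi(\Hc)$. Since $\Phi$ is a biholomorphism, $\ell$ and $\ell'$ are proportional, and therefore equal. Thus $\Lambda$ is a point and $k=1$. This proves Theorem~\ref{thm:homog}.

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Corollary~\ref{cor:adm} we may assume that $\Omega$ is admissible. By Proposition~\ref{prop:symmetric}, it is homogeneous under either hypothesis. Now apply Theorem~\ref{thm:homog}.
\end{proof}

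\begin{proof}[Proof of Theorem~\ref{thm:main}]
A point $\xi\in\overline\Omega$ of maximal norm is a peak point, with peak function $\re\ip{z-\xi,\xi}$. So Theorem~\ref{thm:local} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
On a bounded pseudoconvex domain with $\Cc^1$ boundary, the Bergman metric is complete~\cite{O2}, and there is a unique complete K\"ahler--Einstein metric with Einstein constant $-1$~\cite{CY,MY}. Both metrics are $\Aut(\Omega)$-invariant. If $\Gamma\backslash\Omega$ has finite volume for either one, Theorem~\ref{thm:main} applies. By the Ahlfors--Schwarz lemma for volume forms~\cite[Section 2.4]{K}, the K\"ahler--Einstein volume form is at most a dimensional constant times the Kobayashi--Eisenman volume form. This reduces the remaining case to the K\"ahler--Einstein case.
\end{proof}

\end{document}
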